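\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ii}{\mathrm i}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bx}{\mathbf x}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
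\DeclareMathOperator{\im}{Im}

\title{The monodromy of the elliptic Casimir connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra of rank at least two. We prove the conjecture of Toledano Laredo and Yang that the quantum Weyl group operators of the quantum toroidal algebra of $\g$ give the monodromy of its elliptic Casimir connection. To compare the two sides, we construct from the connection an isomorphism between completions of the quantum toroidal algebra and of the deformed double current algebra. The method also applies to the trigonometric Casimir connection and to the two-parameter algebras of type $\mathsf A$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The rational Casimir connection of a complex simple Lie algebra $\g$ is the flat connection $d-\frac\lambda2\sum_{\alpha>0}\kappa_\alpha\,d\alpha/\alpha$, where $\kappa_\alpha$ is the truncated Casimir element of the root $\alpha$. Toledano Laredo proved that its monodromy is given by the quantum Weyl group operators of $U_\hbar\g$, with $\hbar=\pi\ii\lambda$ \cite{TL1,TL3}. Appel and Toledano Laredo extended this to symmetrisable Kac--Moody algebras \cite{ATL}.

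A trigonometric version, with coefficients in the Yangian, was introduced in \cite{TL2}, together with the conjecture that the quantum loop algebra governs its monodromy. Gautam and Toledano Laredo proved this for tensor products of evaluation modules of $\fsl_2$ \cite{GTL1}. Bezrukavnikov and Okounkov announced a proof for modules of geometric origin (see \cite[\S1.1]{TLY2}). Related results for affine Yangians of type $\mathsf A$ are surveyed in \cite[\S1.2]{Z}.

The main theorem of Toledano Laredo and Yang \cite{TLY2} constructs an elliptic version $\nabla$ for $\g$ of rank at least three. Its coefficients lie in Guay's deformed double current algebra $D$ \cite{G,GY}. They conjecture that its monodromy comes from the quantum Weyl group operators of the quantum toroidal algebra $U$ \cite[Conj.~1.4]{TLY2}, and leave open how modules over the two algebras should be matched. In this paper we provide the matching and prove the conjecture, for every simple $\g\ne\fsl_2$.

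\subsection{The quantum toroidal algebra and $D$}
Let $\wh D$ be the completion of $D$ by total degree. Parallel transport for $\nabla$ converges in $\wh D$. Let $\cJ$ be the kernel of the map $U\to U\g$ which sets $\hbar$ to $0$ and both loop variables to $1$, and let $\wh U$ be the $\cJ$-adic completion of $U$.

\begin{thm}[Theorems \ref{th:hom} and \ref{th:iso}]\label{A}
Let $\g$ be simple of rank $\ge2$. For every $\tau$ in the upper half plane, $\nabla$ determines a homomorphism $\Psi:U\to\wh D$ with $\Psi(\hbar)=\pi\ii\lambda$, which induces an isomorphism $\wh U\cong\wh D$. Moreover, $D$ is the associated graded algebra of $U$ for the filtration in which $\cJ$ has degree one and $\hbar$ has degree two.
\end{thm}

Previously, $D$ was related to $U$ by a two-step degeneration through the affine Yangian \cite{G,GY}. Comparisons of completions were known for quantum loop algebras and Yangians \cite{GTL2}, and for quantum toroidal algebras and affine Yangians of type $\mathsf A$ \cite{BT}. The model for Theorem \ref{A} is the monodromy isomorphism between completed double affine Hecke algebras and rational Cherednik algebras \cite{CEE,TLY1}.

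\subsection{The monodromy theorem}
The elliptic braid group is generated by half-turns $\sigma_{i,k}$, where $i$ is a node of the affine Dynkin diagram and $k\in\Z$. As in the rational case, they act on a module after lifting reflections to the Tits group; call the lifts $\wt\sigma_{i,k}$. On the other side, the Drinfeld generators $x^+_{i,k},x^-_{i,-k}$ of $U$ satisfy the relations of $U_\hbar\fsl_2$, and so define a quantum Weyl group operator $S_{i,k}$. Let $Z$ be the central element of $D$ which appears in $\nabla$, and $h^\vee$ the dual Coxeter number.

\begin{thm}[Theorem \ref{th:mon}]\label{B}
Let $M$ be an integrable $\wh D$-module, regarded as a $U$-module through $\Psi$. The monodromy $\rho$ of $\nabla$ on $M$ is given by
\[\rho(\wt\sigma_{i,k})=e^{\pi\ii Z/h^\vee}\,S_{i,k}\qquad\text{for all } i,k.\]
\end{thm}

The central factor is the monodromy of the abelian part of $\nabla$.

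\subsection{Two variants}
\begin{thm}[Theorems \ref{th:trig} and \ref{th:two}]\hfill
\begin{enumerate}
\item For $\g$ of rank $\ge 2$, there is an isomorphism between the completed quantum loop algebra and the completed Yangian under which the quantum Weyl group operators give the monodromy of the trigonometric Casimir connection.
\item Theorems \ref{A} and \ref{B} extend to the two-parameter algebras of $\fsl_n$, $n\ge3$, with an additional explicit Cartan factor in the monodromy.
\end{enumerate}
\end{thm}

Part (1) proves the conjecture of \cite{TL2} for $\g\neq\fsl_2$, with the deformation parameter formal.

\subsection{Method and scope}
Each wall of $\nabla$ carries a copy of $U_\hbar\fsl_2$ made of flat sections of the adjoint connection, and $\Psi$ sends $x^\pm_{i,k}$ to such sections. Where two walls meet, $\nabla$ is gauge equivalent to a rational Casimir connection of rank two. There we use the theorem of \cite{TL1,TL3}, which is our main external input. Every relation of $U$ involves at most two nodes, so Beck's theorem \cite{B} in rank two then gives all the relations. The view of $U$ as assembled from quantum affine algebras of small rank also underlies the braid group actions constructed in \cite{La}.

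We do not treat numerical values of $\lambda$, the modular direction, or $\g=\fsl_2$, for which \cite{TLY2} defines no connection. We neither use nor prove a PBW theorem for $D$. We do not compare our trigonometric isomorphism with the explicit one of \cite{GTL2}.

\section{The algebras and the connection}

\subsection{Notation}
Let $\g$ be simple of rank $r\ge2$, with Cartan subalgebra $\h$, roots $\Phi\supset\Phi^+$, Weyl group $W$ and coroot lattice $Q^\vee$, whose real span is $\h_\R$. Normalise the invariant form so that long roots have squared length $2$. Then $\sum_{\alpha>0}\alpha(h)\alpha(h')=h^\vee(h,h')$. Let $N$ be the normaliser of the maximal torus $H$ in the simply connected group of $\g$.

A \emph{triple} for $\alpha\in\Phi$ is an $\fsl_2$-triple $(e,f,\alpha^\vee)$ with $e\in\g_\alpha$. It spans $\fsl_2^\alpha$, and defines $\wt n=\exp(e)\exp(-f)\exp(e)\in N$. Choose $X_\alpha\in\g_\alpha$ with $(X_\alpha,X_{-\alpha})=1$, and set
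\[d_\alpha=(\alpha,\alpha)/2,\qquad \kappa_\alpha=X_\alpha X_{-\alpha}+X_{-\alpha}X_\alpha=d_\alpha(ef+fe).\]
If $\beta\ne\pm\alpha$, the $\alpha$-strings through $\beta$ and $-\beta$ span dual $\fsl_2^\alpha$-modules. Hence
\begin{equation}\label{string}
\textstyle\sum_{\gamma\in\Phi\cap(\beta+\Z\alpha)}X_\gamma\otimes X_{-\gamma}\quad\text{is $\fsl_2^\alpha$-invariant.}
\end{equation}
Let $I=\{0,\dots,r\}$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\alpha_0$ the lowest root. Fix triples $(e_i,f_i,h_i)$ for $i\in I$, and set $c_{ij}=\alpha_j(h_i)$.

\subsection{The deformed double current algebra}
For dual bases $\{x_a\},\{x^a\}$ of $\g$, put
\[\nu(x,y)=\tfrac14\textstyle\sum_a\big([x,x_a][x^a,y]+[x^a,y][x,x_a]\big)\in U\g.\]
The algebra $D$ is generated over $\C[\lambda]$ by $U\g$, by $\g$-equivariant linear maps $K,Q,P:\g\to D$, and by a $\g$-invariant element $Z$. We require that $x\otimes v\mapsto K(x)$ and $x\otimes u\mapsto Q(x)$ extend to homomorphisms from $\g[v]$ and $\g[u]$, and that
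\begin{equation}\label{KQ}
[K(x),Q(y)]=P([x,y])+(x,y)Z+\lambda\nu(x,y)\qquad(x,y\in\g).
\end{equation}

This is the presentation of \cite{GY,TLY2}, which we use in rank two as well. There, $Z$ is not a generator, and \eqref{KQ} is imposed only on $X_\beta\otimes X_\gamma$ with $\beta+\gamma\ne0$. The two versions agree. Indeed, the $\g$-submodule generated by these tensors contains $\h\otimes\g_\beta$ and $\g_\beta\otimes\h$, so an equivariant map which kills them has the form $(x,y)Z$.

Set $t_\alpha=\frac\lambda2\kappa_\alpha+Z/h^\vee$. For $h,h'\in\h$, \eqref{KQ} reads
\begin{equation}\label{KQh}
[K(h),Q(h')]=\textstyle\sum_{\alpha>0}\alpha(h)\alpha(h')t_\alpha .
\end{equation}
The element $Z$ is central. This is proved in \cite{GY} for $r\ge3$, and the following argument covers all $r\geq2$. Both $[K(h''),[K(h),Q(h')]]$ and
\[\alpha(h)[K(h''),\kappa_\alpha]=\tfrac12\alpha(h)\alpha(h'')[K(\alpha^\vee),\kappa_\alpha]\]
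are symmetric in $h,h''$. Thus $(h,h')[K(h''),Z]=(h'',h')[K(h),Z]$. Taking $h'\perp h''$ and $(h,h')\ne0$ gives $[K(h''),Z]=0$. The same holds for $Q$, and $\g$-invariance does the rest.

Grade $D$ by $\deg\g=0$, $\deg K=\deg Q=1$ and $\deg P=\deg Z=\deg\lambda=2$. Set $\wh D=\prod_nD_n$. A $\wh D$-module is \emph{integrable} if it is a projective limit of finite-dimensional modules, each killed by $\wh D_{\ge n}$ for some $n$. For example, $\prod_nD_n\otimes_{U\g}V$ is integrable for every finite-dimensional $\g$-module $V$.

\subsection{The quantum toroidal algebra}
Throughout, $\hbar=\pi\ii\lambda$ and $q_i=\exp(\hbar d_{\alpha_i})$. The algebra $U$ is topologically generated over $\C[[\hbar]]$ by $\h$ and elements $x^\pm_{i,k},h_{i,m}$, where $i\in I$, $k,m\in\Z$, $m\ne0$. The $h_{i,m}$ and $\h$ all commute, and
\begin{gather*}
[h,x^\pm_{j,k}]=\pm\alpha_j(h)x^\pm_{j,k},\qquad
[h_{i,m},x^\pm_{j,k}]=\pm\frac{[mc_{ij}]_{q_i}}{m}x^\pm_{j,k+m},\\
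x^\pm_{i,k+1}x^\pm_{j,l}-q_i^{\pm c_{ij}}x^\pm_{j,l}x^\pm_{i,k+1}
=q_i^{\pm c_{ij}}x^\pm_{i,k}x^\pm_{j,l+1}-x^\pm_{j,l+1}x^\pm_{i,k},\\
[x^+_{i,k},x^-_{j,l}]=\delta_{ij}\frac{\psi^+_{i,k+l}-\psi^-_{i,k+l}}{q_i-q_i^{-1}},\\
\operatorname{Sym}_{k_1,\dots,k_n}\sum_{s=0}^n(-1)^s\begin{bmatrix}n\\s\end{bmatrix}_{q_i}
x^\pm_{i,k_1}\cdots x^\pm_{i,k_s}x^\pm_{j,l}x^\pm_{i,k_{s+1}}\cdots x^\pm_{i,k_n}=0 .
\end{gather*}
In the last line $i\ne j$ and $n=1-c_{ij}$. The $\psi^\pm_{i,m}$ are defined by
\[\textstyle\sum_m\psi^\pm_{i,m}z^m=q_i^{\pm h_i}\exp\big(\pm(q_i-q_i^{-1})\sum_{m>0}h_{i,\pm m}z^{\pm m}\big).\]
Both central charges are trivial here. The ideal $\cJ$ is the kernel of the map $U\to U\g$ given by $\hbar\mapsto0$, $x^+_{i,k}\mapsto e_i$, $x^-_{i,k}\mapsto f_i$, $h_{i,m}\mapsto h_i$ and the identity on $\h$.

Suppose that $E,F,h$ satisfy the relations of $U_\hbar\fsl_2$ with parameter $q$. Their \emph{quantum Weyl group operator} acts on vectors of weight $n$ in an integrable module by
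\[S(E,F)=\textstyle\sum_{b-a-c=n}(-1)^bq^{b-ac}E^{(a)}F^{(b)}E^{(c)}.\]
In a Drinfeld--Jimbo algebra, conjugation by $S(E_i,F_i)$ implements Lusztig's automorphism $T_i=T''_{i,1}$ \cite[5.2.1, 37.1.2]{Lu}. We set $S_{i,k}=S(x^+_{i,k},x^-_{i,-k})$.

\subsection{The elliptic Casimir connection}
Fix $\tau$ with $\im\tau>0$. Let $\vartheta$ be the odd theta function with $\vartheta'(0)=1$, $\vartheta(z+1)=-\vartheta(z)$ and $\vartheta(z+\tau)=-e^{-\pi\ii\tau-2\pi\ii z}\vartheta(z)$. The power series in $X$
\[k(z,s,X)=e^{2\pi\ii sX}\frac{\vartheta(z+X)}{\vartheta(z)\vartheta(X)}-\frac1X\]
is odd in $(z,s,X)$, and satisfies
\begin{equation}\label{per}
k(z+m+n\tau,s+n,X)=k(z,s,X)\qquad(m,n\in\Z).
\end{equation}
Moreover, $k(z,0,X)-1/z$ is holomorphic at $z=0$. For $y\in\h_\R$, define a one-form in $z\in\h$ by
\[\omega_y=\sum_{\alpha>0}k\big(\alpha(z),\alpha(y),\tfrac12\ad Q(\alpha^\vee)\big)(t_\alpha)\,d\alpha-K(dz).\]
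The elliptic Casimir connection is $\nabla=d-\omega_0$. Its poles are the \emph{walls} $\alpha(z)=m+n\tau$, and we denote their complement by $\h_{\rm reg}$. It is flat \cite[\S3]{TLY2}. The deduction of flatness from the criterion \cite[Thm.~A]{TLY1} uses only \eqref{KQh}, the current algebra relations and the centrality of $Z$. It is therefore valid for $r=2$.

On the elements $(\ad Q(\alpha^\vee))^nt_\alpha$, the operator $\ad Q(y)$ acts as $\frac12\alpha(y)\ad Q(\alpha^\vee)$. Together with \eqref{KQh}, this gives
\[\omega_y=\Ad(e^{2\pi\ii Q(y)})\,\omega_0 .\]
Let $\Lambda=Q^\vee+\tau Q^\vee$. An element $g\in N\ltimes\Lambda$ with image $n\in N$ acts on $\h$ by $z\mapsto wz+\mu+\tau\mu'$, where $w\in W$ is the class of $n$ and $\mu,\mu'\in Q^\vee$. By \eqref{per},
\begin{equation}\label{equiv}
g^*\omega_{wy+\mu'}=\Ad(n)\,\omega_y .
\end{equation}
Hence $N\ltimes\Lambda$ acts on the flat sections of $\nabla$ with values in an integrable module, by $(gf)(z)=e^{-2\pi\ii Q(\mu')}\,n\,f(g^{-1}z)$.

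\section{Connections of Casimir type}\label{se:local}

In this section, we attach a copy of $U_\hbar\fsl_2$ to each wall, and find the relations between the copies attached to two intersecting walls.

\subsection{Setting}
Let $A=\prod_{n\ge0}A_n$ be a complete graded algebra with a homomorphism $U\g\to A_0$, such that $\g$ acts locally finitely on each $A_n$. Let $\lambda,\mathsf z\in A_{>0}$ be central, and put $t_\alpha=\frac\lambda2\kappa_\alpha+\mathsf z$. An $A$-valued function is holomorphic if each of its components is a holomorphic function with values in a finite-dimensional subspace.

Let $d-\Omega$ be flat, with $\Omega$ of weight zero and with values in $A_{>0}$. On a simply connected domain, iterated integrals give solutions of $dY=\Omega Y$ of weight zero with values in $1+A_{>0}$. By a \emph{solution} we always mean one of these. The functions $YuY^{-1}$, $u\in A$, are the \emph{adjoint sections}. They form an algebra isomorphic to $A$, which contains the constants $\h$.

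Let $p\in\h$, and let $\Sigma\subset\Phi$ be a closed root subsystem. Write
\[a_\alpha(z)=\alpha(z-p),\qquad\Omega_\Sigma=\sum_{\alpha\in\Sigma^+}t_\alpha\frac{da_\alpha}{a_\alpha},\qquad R=\sum_{\alpha\in\Sigma^+}t_\alpha .\]

\begin{definition}
The form $\Omega$ is of \emph{Casimir type $\Sigma$ at $p$} if $\Omega-\Omega_\Sigma$ is holomorphic at $p$ and, for each $\alpha\in\Sigma$, the pullback of $\Omega-t_\alpha\,da_\alpha/a_\alpha$ to the wall $a_\alpha=0$ commutes with $\fsl_2^\alpha$.
\end{definition}

By \eqref{string}, $\Omega_\Sigma$ is itself of Casimir type, and $R-t_\alpha$ commutes with $\fsl_2^\alpha$. In particular, $[R,t_\alpha]=0$.

\begin{prop}\label{pr:type}
Let $p=x+\tau y$ with $x,y\in\h_\R$, and let $\Phi_p=\{\alpha\mid\alpha(p)\in\Z+\tau\Z\}$. Then $\omega_y$ is of Casimir type $\Phi_p$ at $p$.
\end{prop}

\begin{proof}
The polar part is correct by \eqref{per}. Let $\mathsf m:\g[u_1]\otimes\g[u_2]\to D$ be the $\g$-equivariant map given by multiplication in the image of $U(\g[u])$. The operator $\frac12\ad Q(\beta^\vee)$ acts on $X_\beta u_1^a\otimes X_{-\beta}u_2^b$ as $u_1-u_2$. Since $k$ is odd, up to a central one-form we have
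\[\omega_y=\frac\lambda2\sum_{\beta\in\Phi}\mathsf m\big(k(\beta(z),\beta(y),u_1-u_2)\,X_\beta\otimes X_{-\beta}\big)\,d\beta-K(dz).\]
Restrict to the wall of $\alpha\in\Phi_p$ through $p$. On it, $\alpha(z)=m+n\tau$ and $\alpha(y)=n$. The regular parts of the terms $\beta=\pm\alpha$ vanish, since $d\alpha=0$. By \eqref{per}, the factor $k(\cdots)\,d\beta$ is constant along $\alpha$-strings, so the sum of the other terms commutes with $\fsl_2^\alpha$ by \eqref{string}. So does $K(h)$ when $\alpha(h)=0$.
\end{proof}

\subsection{Normal form}

\begin{lemma}\label{le:nf}
Let $\Omega$ be of Casimir type $\Sigma$ at $p$. There is a unique holomorphic germ $G$ at $p$, with values in $1+A_{>0}$, such that $G(p)=1$ and $dG=\Omega G-G\Omega_\Sigma$. It has weight zero, and its restriction to $a_\alpha=0$ commutes with $\fsl_2^\alpha$ for each $\alpha\in\Sigma$.
\end{lemma}

\begin{proof}
Let $\cE$ be the Euler field centred at $p$, and $\eta=\Omega-\Omega_\Sigma$. The radial part of the equation is
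\begin{equation}\label{rad}
\cE G=[R,G]+\eta(\cE)G,\qquad G(p)=1 .
\end{equation}
Both $R$ and $\eta$ have positive degree, and $\eta(\cE)$ vanishes at $p$. So \eqref{rad} has a unique solution, of weight zero, found degree by degree by radial integration.

The form $\Omega'=G^{-1}\Omega G-G^{-1}dG$ is flat and satisfies $\Omega'(\cE)=R$. Its Lie derivative along $\cE$ is therefore $[R,\Omega']$. The same holds for $\Omega_\Sigma$, and hence for the difference
\[\Omega'-\Omega_\Sigma=\textstyle\sum_{\alpha\in\Sigma^+}(G^{-1}t_\alpha G-t_\alpha)\,da_\alpha/a_\alpha+\text{(holomorphic)}.\]
If this were nonzero, its component of lowest degree would be invariant under dilations centred at $p$. But it tends to $0$ under these dilations, because $G(p)=1$. Thus $\Omega'=\Omega_\Sigma$.

On the wall $a_\alpha=0$, both $\eta(\cE)$ and $R-t_\alpha$ commute with $\fsl_2^\alpha$. So does the solution of \eqref{rad} on this wall with $R$ replaced by $R-t_\alpha$. That solution commutes with $t_\alpha$, so it solves \eqref{rad} and is the restriction of $G$.
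\end{proof}

\subsection{Adapted solutions}
Let $L$ be a wall, with an equation $a$ whose linear part is a root $\alpha$. Let $p\in L$ lie on no other wall, and suppose that $\Omega$ is of Casimir type $\{\pm\alpha\}$ at $p$. Fix a branch of $\log a$. A solution $Y$ is \emph{adapted} to $L$ if $Y=G\,a^{t_\alpha}$, where $G$ is holomorphic at $p$ and $G|_L$ commutes with $\fsl_2^\alpha$.

\begin{lemma}\label{le:ad}\hfill
\begin{enumerate}
\item Adapted solutions exist. Any two differ by right multiplication by a constant which commutes with $\fsl_2^\alpha$.
\item Let $s$ be the reflection in $L$, and suppose that $s^*\Omega=\Ad(\wt n)\Omega$ for a triple of $\alpha$. If $Y$ is adapted, then the continuation of $\Ad(\wt n)Y(sz)$ along a counterclockwise half-turn of $a$ is $Y(z)e^{\pi\ii t_\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Existence follows from Lemma \ref{le:nf}. If $G'a^{t_\alpha}=Ga^{t_\alpha}c$, then $a^{t_\alpha}c\,a^{-t_\alpha}=G^{-1}G'$ is holomorphic at $p$. Each component of the left side is a polynomial in $\log a$. Therefore $[t_\alpha,c]=0$, and $c=(G^{-1}G')|_L$.

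(2) By (1), we may take $G$ as in Lemma \ref{le:nf}. By uniqueness, $\Ad(\wt n)G(sz)=G(z)$. So $\Ad(\wt n)Y(sz)=G(z)(-a)^{t_\alpha}$, and the claim follows.
\end{proof}

By (1), an adapted solution stays adapted when $p$ moves along $L$ off the other walls. Also, for $u\in U\fsl_2^\alpha[[\lambda]]$, the adjoint section $YuY^{-1}$ does not depend on the adapted solution $Y$.

For the elliptic connection and the wall $\alpha(z)=m+n\tau$, we call a solution $Y$ of $\nabla$ adapted if $e^{2\pi\ii Q(y)}Y$ is adapted for $\omega_y$, where $\alpha(y)=n$. The choice of $y$ is immaterial, since $Q(y')$ commutes with $\fsl_2^\alpha$ when $\alpha(y')=0$.

\subsection{The rational monodromy theorem}
Let $\fl$ be a simple Lie algebra of rank two, with an invariant form and simple roots $\beta_1,\beta_2$. Take $A=U\fl[[\lambda]]$, $\mathsf z=0$, and the rational Casimir connection of $\fl$. Its De Concini--Procesi solutions \cite{DCP} on the fundamental chamber are
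\[Y_i=H_i(\beta_i/x)\,\beta_i^{t_{\beta_i}}x^{R-t_{\beta_i}},\qquad x=\beta_1+\beta_2,\]
where $H_i$ is holomorphic at $0$ and $H_i(0)=1$. Clearly $Y_i$ is adapted to the wall $\beta_i=0$.

The main theorem of \cite[\S\S8--10]{TL3}, which rests on \cite[\S\S8--9]{TL1}, is an equivalence of $U_\hbar\fl$ and $U\fl[[\lambda]]$ as quasi-Coxeter quasitriangular quasibialgebras. We need the following part of it. In (b), we have removed the common factor $q_i^{h_i^2/4}$ from the local monodromies.

\begin{theorem}[Toledano Laredo]\label{th:TL}
There are $\C[[\lambda]]$-algebra isomorphisms $\psi_1,\psi_2:U_\hbar\fl\to U\fl[[\lambda]]$, equal to the identity modulo $\lambda$ and on the Cartan subalgebra, with the following properties.
\begin{enumerate}
\item[(a)] $Y_1\psi_1(u)Y_1^{-1}=Y_2\psi_2(u)Y_2^{-1}$ for all $u$.
\item[(b)] $\psi_i$ maps $U_\hbar\fsl_2^{\beta_i}$ onto $U\fsl_2^{\beta_i}[[\lambda]]$, and $\psi_i(S(E_i,F_i))=\wt n_i\,e^{\pi\ii\lambda\kappa_{\beta_i}/2}$ on finite-dimensional modules.
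\item[(c)] On $U_\hbar\fsl_2^{\beta_i}$, the map $\psi_i$ takes the Drinfeld--Jimbo coproduct to the cocommutative one conjugated by the rank one twist. This twist is defined by the dynamical KZ equation of $\fsl_2^{\beta_i}$, so it depends only on $d_{\beta_i}$.
\end{enumerate}
\end{theorem}

\begin{lemma}
As elements of $U\fsl_2[[\lambda]]$, $\be=\psi_i(E_i)$ and $\bff=\psi_i(F_i)$ depend only on $d_{\beta_i}$, and not on $\fl$ or $i$.
\end{lemma}

\begin{proof}
By (c), two choices differ by a bialgebra automorphism of $U_\hbar\fsl_2$ which is the identity on $h$ and modulo $\hbar$. The image of $E$ is skew-primitive of the same type and weight as $E$. The lowest order term of any such element is primitive in $U\fsl_2$, hence a multiple of $e$. By induction on the order, $E\mapsto cE$ with $c\in1+\hbar\C[[\hbar]]$. Likewise $F$ is rescaled, necessarily by $c^{-1}$. This multiplies $S(E,F)$ by $c^{-h}$, so $c=1$ by (b).
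\end{proof}

Each triple $(e,f,\alpha^\vee)$ in $\g$ thus gives elements $\be,\bff\in U\fsl_2^\alpha[[\lambda]]$ of weights $\pm\alpha$. They reduce to $e,f$ modulo $\lambda$, and
\begin{equation}\label{S}
S(\be,\bff)=\wt n\,e^{\pi\ii\lambda\kappa_\alpha/2}.
\end{equation}
Replacing $(e,f)$ by $(ce,c^{-1}f)$ multiplies $\be$ by $c$ and $\bff$ by $c^{-1}$. For $\fl=\fsl_2\oplus\fsl_2$, these elements give (a) and (b) trivially, with $Y_1=Y_2=\beta_1^{t_{\beta_1}}\beta_2^{t_{\beta_2}}$.

\subsection{Two intersecting walls}
Let $\Omega$ be of Casimir type $\Sigma$ at $p$. Assume that $\Sigma$ has rank two, and let $\fl\subset\g$ be the corresponding semisimple subalgebra. Consider a chamber $\cC\subset p+\h_\R$ of the arrangement $\{a_\alpha=0\}$, near $p$. Its two walls have equations $a_\alpha,a_\beta$ which are positive on $\cC$. A \emph{marking} of $\cC$ is a choice of triples for $\alpha$ and $\beta$.

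Let $Y_\alpha$ be adapted to $a_\alpha=0$, for the branch of $\log a_\alpha$ which is real on $\cC$. Set
\begin{equation}\label{phi}
\varphi_\cC(E_\alpha)=Y_\alpha\be_\alpha Y_\alpha^{-1},\qquad
\varphi_\cC(F_\alpha)=Y_\alpha\bff_\alpha Y_\alpha^{-1},\qquad
\varphi_\cC(h_\alpha)=\alpha^\vee,
\end{equation}
and similarly for $\beta$.

\begin{prop}\label{pr:two}\hfill
\begin{enumerate}
\item The formulas \eqref{phi} define a homomorphism from $U_\hbar\fl$ to the adjoint sections over $\cC$.
\item Let $\varepsilon=\pm1$. Let $\cC'$ be the mirror image of $\cC$ in $a_\alpha=0$, with the marking transported by $\wt n_\alpha^{\,\varepsilon}$. The continuation of $\varphi_{\cC'}(u)$ to $\cC$ through the half plane $\varepsilon\im a_\alpha<0$ is $\varphi_\cC(T_\alpha^\varepsilon u)$.
\end{enumerate}
\end{prop}

\begin{proof}
Multiplication by the germ $G$ of Lemma \ref{le:nf} takes adapted solutions for $\Omega_\Sigma$ to adapted solutions for $\Omega$. The element $\mathsf z$ contributes only central factors. We may therefore assume that $\Omega=\Omega_\Sigma$, $\mathsf z=0$ and $A=U\fl[[\lambda]]$.

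By Theorem \ref{th:TL}(a), $\varphi_\cC(u)=Y_\alpha\psi_\alpha(u)Y_\alpha^{-1}$, where $Y_\alpha$ is the De Concini--Procesi solution. This proves (1).

Let $\varepsilon=1$. By equivariance, $\varphi_{\cC'}(u)(z)=\Ad(\wt n_\alpha)\varphi_\cC(u)(s_\alpha z)$. By Lemma \ref{le:ad}(2), its continuation is
\[Y_\alpha\cdot\Ad(e^{\pi\ii t_\alpha}\wt n_\alpha)(\psi_\alpha(u))\cdot Y_\alpha^{-1}.\]
By \eqref{S}, the middle factor agrees with $\psi_\alpha(T_\alpha u)$ on all finite-dimensional modules. These separate the elements of $U\fl[[\lambda]]$, so (2) holds. The case $\varepsilon=-1$ follows by exchanging $\cC$ and $\cC'$.
\end{proof}

\section{The homomorphism $U\to\wh D$}

\subsection{Construction}\label{ss:con}
Consider the alcove and the tube over it,
\[\mathfrak A=\{y\in\h_\R\mid\alpha_i(y)+\delta_{i0}>0\text{ for all } i\in I\},\qquad\cT=\h_\R+\tau\mathfrak A .\]
The tube is convex and contained in $\h_{\rm reg}$. The functions $b_i(z)=\alpha_i(z)+\delta_{i0}\tau$ have positive imaginary part on it. Let $L_{i,k}$ be the wall $b_i+k=0$. The points $x+\tau y\in L_{i,k}$ with $y$ in the $i$th open facet of $\mathfrak A$ form a convex subset of $\partial\cT$, and lie on no other wall.

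Let $Y_{i,k}$ be a solution of $\nabla$ on $\cT$ which is adapted to $L_{i,k}$ at these points, for the branch $0<\arg(b_i+k)<\pi$. Define adjoint sections on $\cT$ by
\begin{equation}\label{def}
\bx^+_{i,k}=Y_{i,k}\,\be_i\,Y_{i,k}^{-1},\qquad\bx^-_{i,k}=Y_{i,-k}\,\bff_i\,Y_{i,-k}^{-1}.
\end{equation}
Fix $z_0\in\cT$, and let $Y_0$ be the solution with $Y_0(z_0)=e^{-K(z_0)}$. We use $Y_0$ to identify the adjoint sections on $\cT$ with $\wh D$, and the $M$-valued flat sections on $\cT$ with $M$.

\begin{theorem}\label{th:hom}
There is a unique continuous homomorphism $\Psi:U\to\wh D$ which is the identity on $\h$, and sends $\hbar$ to $\pi\ii\lambda$ and $x^\pm_{i,k}$ to $\bx^\pm_{i,k}$.
\end{theorem}

The rest of this section contains the proof.

\subsection{Reduction to pairs of nodes}
For $m>0$, the element $h_{i,\pm m}$ is a universal polynomial over $\C[[\hbar]]$ in the elements $q_i^{\mp h_i}[x^+_{i,\pm s},x^-_{i,0}]$, $s>0$. This defines $\Psi(h_{i,\pm m})$. The relations with $\h$ hold because the $Y_{i,k}$ have weight zero. Every other relation involves at most two nodes, and every node has a neighbour. It therefore suffices to treat each pair $J=\{i,j\}$ with $i\ne j$.

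Since $r\ge2$, the $i$th and $j$th facets of $\mathfrak A$ meet in a face of codimension two. Let $y_J$ be a point in its relative interior. The roots which are integral on $y_J$ form a closed subsystem $\Phi_J$ with base $\alpha_i,\alpha_j$. Let $\g_J$ be the corresponding subalgebra of rank two. In the coordinate $\xi=z-\tau y_J$, we have $b_i=\alpha_i(\xi)$ and $b_j=\alpha_j(\xi)$.

If $B\subset\h_\R$ is a small ball around $y_J$, the only walls which meet $\h_\R+\tau B$ are
\begin{equation}\label{arr}
\beta(\xi)=m,\qquad\beta\in\Phi_J,\ m\in\Z .
\end{equation}
By Proposition \ref{pr:type}, Section \ref{se:local} applies to $\omega_{y_J}$ at every point with $\xi$ real. We transfer its conclusions to $\nabla$ by the constant gauge transformation $e^{-2\pi\ii Q(y_J)}$.

\subsection{Orthogonal nodes}
Suppose that $c_{ij}=0$, so that $\Phi_J=\{\pm\alpha_i,\pm\alpha_j\}$. Near a point of $L_{i,k}\cap L_{j,l}$ with $\xi$ real, Lemma \ref{le:nf} gives a solution
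\[e^{-2\pi\ii Q(y_J)}\,G\,(b_i+k)^{t_{\alpha_i}}(b_j+l)^{t_{\alpha_j}},\]
which is adapted to both walls. Since $\fsl_2^{\alpha_i}$ and $\fsl_2^{\alpha_j}$ commute, every $\bx^\pm_{i,k}$ commutes with every $\bx^+_{j,l}$ and $\bx^-_{j,l}$. This gives all the relations which involve both $i$ and $j$.

\subsection{Adjacent nodes}\label{ss:adj}
Suppose that $c_{ij}\ne0$, so that $\g_J$ is simple. We first recall Beck's theorem \cite[Def.~4.6, Thm.~4.7]{B}. Let $U_\hbar(L\g_J)$ be the Drinfeld--Jimbo algebra of the affinisation of $\g_J$, with trivial central charge. It has generators $E_c,F_c$, where $c$ runs over three nodes which include $i$ and $j$. Let $\varpi_i$ be the fundamental coweight of $\g_J$ dual to $\alpha_i$, and $T_{\varpi_i}$ the braid group automorphism attached to translation by $\varpi_i$. For suitable signs, the elements
\begin{equation}\label{beck}
x^+_{i,k}=\pm T_{\varpi_i}^{-k}(E_i),\qquad x^-_{i,k}=\pm T_{\varpi_i}^{k}(F_i),
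\end{equation}
and their analogues for $j$, satisfy the defining relations of $U$ with indices in $J$. Modulo $\hbar$, $U_\hbar(L\g_J)$ is $U(\g_J[t^{\pm1}])$, and these elements become $e_i\otimes t^k$ and $f_i\otimes t^k$. Beck's operators $T_c$ differ from ours only by signs on the generators. His identities hold over $\C(q)$, and hence in the $\hbar$-adic Drinfeld--Jimbo algebra, which is torsion free.

The arrangement \eqref{arr} cuts $\h_\R$ into chambers, each the product of a triangle and a vector space. The affine Weyl group of $\g_J$ permutes them simply transitively. Let $\Delta$ be the fundamental chamber. The walls of every chamber are then labelled by the three nodes.

For a chamber $\Delta'$, the convex set $\Delta'+\tau B$ avoids the walls and meets $\cT$ in a nonempty convex set. We may therefore regard adjoint sections over $\Delta'$ as adjoint sections over $\cT$.

Mark $\Delta'$ by choosing a triple for the inward root of each of its three walls. Any two of these walls meet at a point $p$ where $\Phi_p$ has rank two, and has the two inward roots as a base. Each Drinfeld--Jimbo relation involves at most two nodes. By Proposition \ref{pr:two}(1), the formulas \eqref{phi} therefore define a homomorphism
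\[\varphi_{\Delta'}:U_\hbar(L\g_J)\to\wh D .\]

Let $\Delta''$ be the mirror image of $\Delta'$ in its wall labelled $c$, and let $a$ be the equation of that wall which is positive on $\Delta'$. Put $\varepsilon=1$ if the linear part of $a$ is a negative root of $\Phi_J$, and $\varepsilon=-1$ otherwise. Positive roots of $\Phi_J$ have positive imaginary part on $\cT$, in the coordinate $\xi$. Thus $\varepsilon\im a<0$ on $\cT$. For the transported marking of $\Delta''$, Proposition \ref{pr:two}(2) gives
\begin{equation}\label{cross}
\varphi_{\Delta''}=\varphi_{\Delta'}\circ T_c^\varepsilon .
\end{equation}
Indeed, it suffices to check this on the generators attached to each node $c'$, and this is done at a vertex of the triangle common to the walls $c$ and $c'$.

Mark $\Delta$ by the images of the Chevalley generators under $\hbar\mapsto0$, $t\mapsto1$. The degree zero component of $\varphi_\Delta$ is then this evaluation map.

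Write translation by $k\varpi_i$ as $s_{c_1}\cdots s_{c_l}\,\pi$, where the word is reduced and $\pi$ is a diagram automorphism. With $\varepsilon$ the sign of $k$, we have
\[T_{\varpi_i}^k=T_{c_1}^\varepsilon\cdots T_{c_l}^\varepsilon\,\pi .\]
The chambers $\Delta_m=s_{c_1}\cdots s_{c_m}\Delta$ form a minimal gallery from $\Delta$ to $\Delta_l=\Delta+k\varpi_i$. The equation of the $m$th wall crossed which is positive on $\Delta_{m-1}$ is positive on $\Delta$ and negative on $\Delta+k\varpi_i$. Its linear part is therefore a negative root if $k>0$, and a positive root if $k<0$. Applying \eqref{cross} along the gallery gives
\[\varphi_\Delta\circ T_{\varpi_i}^k=\varphi_{\Delta_l}\circ\pi .\]

The wall of $\Delta_l$ labelled $\pi(i)$ is $L_{i,-k}$, with inward equation $b_i-k$. The branch of $\log(b_i-k)$ which is real on $\Delta_l$ continues to the branch used on $\cT$ in \S\ref{ss:con}. Hence $\varphi_\Delta(T^k_{\varpi_i}E_i)$ is a complex multiple of $\bx^+_{i,-k}$, and $\varphi_\Delta(T^k_{\varpi_i}F_i)$ is a complex multiple of $\bx^-_{i,k}$.

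By \eqref{beck}, $\varphi_\Delta(x^\pm_{i,k})$ is thus a complex multiple of $\bx^\pm_{i,k}$. The two have the same degree zero component, namely $e_i$ or $f_i$, so they are equal. The same holds for $j$. Beck's theorem now gives all the relations with indices in $J$, which proves Theorem \ref{th:hom}.\qed

\section{The monodromy}

\subsection{The elliptic braid group}
The elliptic braid group $\mathcal B$ is the orbifold fundamental group of $\h_{\rm reg}/(W\ltimes\Lambda)$. It consists of pairs $(g,\gamma)$, where $g\in W\ltimes\Lambda$ and $\gamma$ is a homotopy class of paths in $\h_{\rm reg}$ from $gz_0$ to $z_0$. The product $(g,\gamma)(g',\gamma')$ is $gg'$, with the path $g(\gamma')$ followed by $\gamma$.

Taking $g\in N\ltimes\Lambda$ instead gives an extension $\wt{\mathcal B}$ of $\mathcal B$ by $H$. The monodromy of $\nabla$ on an integrable module $M$ is the representation $\rho$ of $\wt{\mathcal B}$ in which $\rho(g,\gamma)f$ is the continuation of $gf$ along $\gamma$. The torus $H$ acts through the weight decomposition of $M$. On the zero weight space, $\rho$ descends to $\mathcal B$.

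Let $s_{i,k}\in W\ltimes\Lambda$ be the reflection in $L_{i,k}$. The tubes $\cT$ and $s_{i,k}\cT$ are joined by the convex \emph{gaps}
\[\Gamma_{i,l}=\{x+\tau y\mid y\text{ in the $i$th open facet of }\mathfrak A,\ 0<\alpha_i(x)+l<1\},\qquad l\in\Z .\]
Let $\sigma_{i,k}=(s_{i,k},\gamma_{i,k})$, where $\gamma_{i,k}$ passes from $s_{i,k}\cT$ to $\cT$ through $\Gamma_{i,k}$. Near $L_{i,k}$, this path is a counterclockwise half-turn of $b_i+k$. Let $\wt\sigma_{i,k}\in\wt{\mathcal B}$ be the lift of $\sigma_{i,k}$ whose image in $N$ is $\wt n_i$.

\begin{lemma}
The $\sigma_{i,k}$ generate $\mathcal B$. Hence $H$ and the $\wt\sigma_{i,k}$ generate $\wt{\mathcal B}$.
\end{lemma}

\begin{proof}
Since $s_{i,k}\Gamma_{i,k+1}=\Gamma_{i,k}$, the path of $\sigma_{i,k}\sigma_{i,k+1}$ leaves $\cT$ and returns through the same gap. So this product is translation by $\alpha_i^\vee$, with a path inside $\cT$. The stabiliser of $\cT$ in $W\ltimes\Lambda$ is $Q^\vee$. We thus obtain every element whose path lies in $\cT$.

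The $y$-coordinate of a generic path avoids the faces of codimension two of the alcoves. Such a path passes from tube to tube through finitely many gaps. If the last of them is $\Gamma_{i,k}$, left multiplication by $\sigma_{i,k}^{-1}$ removes that crossing. We conclude by induction.
\end{proof}

\subsection{The quantum Weyl group operators}

\begin{theorem}\label{th:mon}
On any integrable $\wh D$-module, $\rho(\wt\sigma_{i,k})=e^{\pi\ii Z/h^\vee}S_{i,k}$, where $U$ acts through $\Psi$.
\end{theorem}

\begin{proof}
Let $p=x+\tau y$ be a point of $L_{i,k}$ as in \S\ref{ss:con}. Since $s_{i,k}$ fixes $p$, \eqref{equiv} gives $s_{i,k}^*\omega_y=\Ad(\wt n_i)\omega_y$. In the gauge $e^{2\pi\ii Q(y)}$, the lift of $s_{i,k}$ acts by $f(z)\mapsto\wt n_if(s_{i,k}z)$. By Lemma \ref{le:ad}(2) and \eqref{S}, for $v\in M$ we get
\[\rho(\wt\sigma_{i,k})(Y_{i,k}v)=Y_{i,k}\,e^{\pi\ii t_{\alpha_i}}\wt n_i\,v=e^{\pi\ii Z/h^\vee}\,Y_{i,k}\,S(\be_i,\bff_i)\,v .\]
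By \eqref{def}, $Y_{i,k}S(\be_i,\bff_i)Y_{i,k}^{-1}=S(\bx^+_{i,k},\bx^-_{i,-k})=S_{i,k}$.
\end{proof}

\section{The isomorphism of completions}

Filter $U$ by $F_n=\sum_{a\ge0}\hbar^a\cJ^{n-2a}$, where $\cJ^m=U$ for $m\le0$. Since $F_{2n}\subset\cJ^n\subset F_n$, this filtration defines the completion $\wh U$. The degree zero component of $\Psi$ is the map $U\to U\g$ with kernel $\cJ$. Hence $\Psi(F_n)\subset\wh D_{\ge n}$.

\begin{theorem}\label{th:iso}
The map $\gr\Psi:\gr U\to D$ is an isomorphism. Consequently, $\Psi$ induces an isomorphism $\wh U\to\wh D$.
\end{theorem}

We prove this in the rest of the section. The point is that $D$ is quadratic over $U\g[\lambda]$, so that only its components of degree at most two need to be controlled.

\subsection{A quadratic presentation of $D$}
Let $\mathfrak F$ be the graded algebra generated by $U\g$, a central element $\lambda$ and equivariant maps $K,Q$, with no other relations. As a vector space, $\mathfrak F=T(\g\oplus\g)\otimes U\g[\lambda]$. Let $\mathcal R\subset\mathfrak F_2$ be spanned by the elements
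\begin{align*}
&\textstyle\sum_a[K(x_a),K(y_a)],\quad\sum_a[Q(x_a),Q(y_a)],&&\textstyle\text{where }\sum_a[x_a,y_a]=0,\\
&\textstyle\sum_a\big([K(x_a),Q(y_a)]-\lambda\nu(x_a,y_a)\big),&&\textstyle\text{where }\sum_a[x_a,y_a]=0,\ \sum_a(x_a,y_a)=0 .
\end{align*}

\begin{lemma}\label{le:quad}
We have $D=\mathfrak F/(\mathcal R)$, and the map $U\g\to D_2$, $u\mapsto\lambda u$, is injective.
\end{lemma}

\begin{proof}
By the Gabber--Kac theorem, $\g[u]$ is generated by $\g$ and $e_0\otimes u$, subject to the affine Chevalley--Serre relations which do not involve $f_0$ (see \cite[\S2]{GY}). Since $c_{0j}\ge-1$, these relations have degree at most two in $u$. So the first line of $\mathcal R$ presents the two current algebras. The second line says exactly that $P$ and $Z$ can be defined by \eqref{KQ}.

Since $\mathcal R$ is $\g$-stable, the degree two part of the ideal $(\mathcal R)$ is $\mathcal R\cdot U\g$. The projection $\mathcal R\to(\g\oplus\g)^{\otimes2}$ is injective, so $\mathcal R\cdot U\g$ meets $\lambda U\g$ trivially.
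\end{proof}

\subsection{The classical limit of $U$}
Let $\mathfrak c$ be the universal central extension of $\g[s^{\pm1},t^{\pm1}]$. By \cite{K}, its centre is the space of one-forms modulo exact ones, and
\begin{equation}\label{kassel}
[x\otimes a,y\otimes b]=[x,y]\otimes ab+(x,y)\,\overline{b\,da}.
\end{equation}
The presentation of $\mathfrak c$ in \cite[Prop.~3.5]{MRY} is the classical limit of the relations of $U$, with the central charges restored. It gives a surjection $U\mathfrak c\to U/\hbar U$ such that
\[e_i\otimes s^{\delta_{i0}}t^k\mapsto x^+_{i,k},\qquad f_i\otimes s^{-\delta_{i0}}t^k\mapsto x^-_{i,k}.\]
Let $\mathfrak m=(s-1,t-1)$, and let $\bar\cJ$ be the image of $\cJ$ in $U/\hbar U$. It is generated by $\g\otimes\mathfrak m$ and the centre of $\mathfrak c$. By \eqref{kassel}, both $\g\otimes\mathfrak m^2$ and the centre map into $\bar\cJ^2$.

From the definition of the filtration,
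\[\gr_0U=U\g,\qquad\gr_1U=\bar\cJ/\bar\cJ^2,\qquad\gr_2U/\hbar\gr_0U=\bar\cJ^2/\bar\cJ^3 .\]
Therefore $\gr U$ is generated by $U\g$, the class of $\hbar$, and the classes in $\gr_1U$ of
\[K'(x)=-x\otimes(t-1),\qquad Q'(x)=\tfrac1{2\pi\ii}\,x\otimes\big((s-1)-\tau(t-1)\big).\]
We obtain a surjection $\chi:\mathfrak F\to\gr U$ with $K\mapsto K'$, $Q\mapsto Q'$ and $\lambda\mapsto\hbar/\pi\ii$.

\subsection{End of the proof}
Work modulo $\wh D_{\ge2}$. Then $\omega_y\equiv-K(dz)$, $\be_i\equiv e_i$ and $\bff_i\equiv f_i$. For $p=x+\tau y\in L_{i,k}$ as in \S\ref{ss:con}, we may take
\[Y_{i,k}\equiv1-2\pi\ii Q(y)-K(z-p),\qquad Y_0\equiv1-K(z).\]
Here $\alpha_i(y)=-\delta_{i0}$ and $\alpha_i(p)=-k-\delta_{i0}\tau$. Thus
\begin{align*}
\Psi(x^+_{i,k})&\equiv e_i+\delta_{i0}(2\pi\ii Q-\tau K)(e_i)-kK(e_i),\\
\Psi(x^-_{i,k})&\equiv f_i-\delta_{i0}(2\pi\ii Q-\tau K)(f_i)-kK(f_i).
\end{align*}
The homomorphism $\mathfrak c\to D/D_{\ge2}$ induced by $\Psi$ therefore agrees on generators, and hence everywhere, with the one which kills the centre and sends
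\[x\otimes s^at^b\mapsto x+a(2\pi\ii Q-\tau K)(x)-bK(x).\]
It follows that $\gr\Psi$ takes $K'$ to $K$ and $Q'$ to $Q$. In other words, $\gr\Psi\circ\chi$ is the projection $\mathfrak F\to D$.

Let $\varrho\in\mathcal R$. By \eqref{kassel}, and because $\overline{a\,da}=0$, the image of $\chi(\varrho)$ in $\bar\cJ^2/\bar\cJ^3$ is zero. So $\chi(\varrho)=\chi(\lambda u)$ for some $u\in U\g$. Applying $\gr\Psi$ gives $\lambda u=0$ in $D$, whence $u=0$ by Lemma \ref{le:quad}.

Thus $\chi$ factors through a surjection $D\to\gr U$, of which $\gr\Psi$ is a left inverse. Both maps are isomorphisms, which proves Theorem \ref{th:iso}.\qed

\section{Two variants}

\subsection{The trigonometric connection}
Let $\mathsf Y$ be the Yangian of $\g$ with deformation parameter $\lambda/2$. It is generated by $\g$ and an equivariant map $\mathsf J:\g\to\mathsf Y$, and is graded by $\deg\g=0$ and $\deg\mathsf J=\deg\lambda=1$. After rescaling $\h$ by $2\pi\ii$, the flat connection of \cite{TL2} is $d-\Omega$, where
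\[\Omega=\frac{\pi\lambda}2\sum_{\beta\in\Phi}\cot(\pi\beta)\,X_\beta X_{-\beta}\,d\beta-c\,\mathsf J(dz)\]
for a nonzero constant $c$. The affine braid group is generated by the half-turns around the walls of $\mathfrak A$. We lift them by the $\wt n_i$, $i\in I$.

\begin{theorem}\label{th:trig}
There is a homomorphism $\Psi^{\rm trig}:U_\hbar(L\g)\to\wh{\mathsf Y}$ which induces an isomorphism of completions. On any integrable $\wh{\mathsf Y}$-module, the monodromy of the $i$th half-turn is $S(E_i,F_i)$.
\end{theorem}

This applies to $V[[\lambda]]$ for every finite-dimensional module $V$ over the Yangian at $\lambda=1$, with $\mathsf J$ rescaled by $\lambda$.

\begin{proof}
On a wall $\alpha\in\Z$, the form $\cot(\pi\beta)\,d\beta$ is constant along $\alpha$-strings. By \eqref{string}, $\Omega$ is of Casimir type at every point, with $\mathsf z=0$. Any two walls of $\mathfrak A$ meet. By Proposition \ref{pr:two}(1), the formulas \eqref{phi} therefore define a homomorphism from $U_\hbar(L\g)$ to the adjoint sections over $\mathfrak A$. This is $\Psi^{\rm trig}$, and the monodromy is given by Lemma \ref{le:ad}(2) and \eqref{S}.

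Trivialise by the solution with value $e^{-c\mathsf J(z_0)}$ at some $z_0\in\mathfrak A$. Modulo $\lambda$ and terms of degree two, the computation of the previous section gives $E_i\mapsto e_i$ and $F_i\mapsto f_i$ for $i\ne0$, and $E_0\mapsto e_0-c\mathsf J(e_0)$. Filter $U_\hbar(L\g)$ by the powers of the kernel of its evaluation map to $U\g$. The image of $\gr\Psi^{\rm trig}$ contains $\g$, $\lambda$ and $\mathsf J(e_0)$, so this map is onto.

By \cite[\S6]{GTL2}, $\gr U_\hbar(L\g)\cong\mathsf Y$. So $\gr\Psi^{\rm trig}$ is a surjective graded endomorphism of $\mathsf Y$, bijective in degree zero. Each $\mathsf Y_n$ is a Noetherian $U\g$-module, so the endomorphism is injective.
\end{proof}

\subsection{Two parameters in type $\mathsf A$}
Let $\g=\fsl_n$ with $n\ge3$, and let $\alpha_i=\epsilon_i-\epsilon_{i+1}$, with indices modulo $n$. Let $\mu$ be a second central parameter of degree two. The algebra $D_{\lambda,\beta}$ of \cite{G,GY}, where $\mu=\beta-\lambda/2$, is obtained by adding $\mu$ times the traceless part of the matrix $xy+yx$ to the right side of \eqref{KQ}. Then $Z$ is still central, and \eqref{KQh} holds with
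\[t_\alpha=\frac\lambda2\kappa_\alpha+\frac Zn+\frac{2\mu}n\,\eta_\alpha,\qquad\eta_{\epsilon_a-\epsilon_b}=E_{aa}+E_{bb}-\frac2n\,\mathrm{Id}.\]
With these $t_\alpha$, the form $\omega_0$ again defines a flat connection, as in \cite[\S3.3]{TLY2}.

Put $\mathsf d=e^{4\pi\ii\mu/n}$ and $m_{i,i\pm1}=\pm1$. The two-parameter quantum toroidal algebra $U_{\mathsf d}$ \cite{VV}, over $\C[[\hbar,\mu]]$, has the generators and relations of $U$ with one change. For adjacent $i,j$, the relations are imposed after multiplying $x^\pm_{i,k},h_{i,k}$ by $\mathsf d^{\,km_{ij}/2}$, and $x^\pm_{j,k},h_{j,k}$ by $\mathsf d^{\,km_{ji}/2}$. We complete it at the kernel of the evaluation map to $U\g$, which now also kills $\mu$.

\begin{theorem}\label{th:two}
The formulas \eqref{def} define an isomorphism $\wh U_{\mathsf d}\to\wh D_{\lambda,\beta}$, and
\[\rho(\wt\sigma_{i,k})=e^{\pi\ii Z/n}\,\mathsf d^{\,\eta_{\alpha_i}/2}\,S_{i,k}.\]
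\end{theorem}

\begin{proof}
The root $\alpha$ vanishes on $\eta_\alpha$, and on the sum of the $\eta_\gamma$ over any $\alpha$-string with $\gamma\neq\pm\alpha$. Hence Proposition \ref{pr:type} and Lemmas \ref{le:nf} and \ref{le:ad} hold for the new $t_\alpha$, with the same proofs.

In the model $\Omega_\Sigma$, the new adapted solutions on a chamber are the old ones multiplied by $\prod_{\gamma\in\Sigma^+}|a_\gamma|^{2\mu\eta_\gamma/n}$. So Proposition \ref{pr:two}(1) is unchanged, while the continuation in (2) acquires the factor $\Ad(\mathsf d^{\,\varepsilon\eta_\alpha/2})$. The case of orthogonal nodes is also unchanged.

In \S\ref{ss:adj}, $\Phi_J$ has type $\mathsf A_2$. The gallery from $\Delta$ to $\Delta+k\varpi_i$ crosses $|k|$ walls of $\alpha_i$ and $|k|$ walls of $\alpha_i+\alpha_j$. Therefore
\[\varphi_{\Delta_l}\circ\pi=\Ad\big(\mathsf d^{\,k(\eta_{\alpha_i}+\eta_{\alpha_i+\alpha_j})/2}\big)\circ\varphi_\Delta\circ T^k_{\varpi_i}.\]
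Since $\alpha_i(\eta_{\alpha_i}+\eta_{\alpha_i+\alpha_j})=m_{ij}$, we get $\varphi_\Delta(x^\pm_{i,k})=\mathsf d^{\,km_{ij}/2}\,\bx^\pm_{i,k}$. The $\bx^\pm_{i,k}$ thus satisfy the relations of $U_{\mathsf d}$.

The proof of Theorem \ref{th:mon} gives the stated monodromy. The proof of Theorem \ref{th:iso} applies with both $\hbar$ and $\mu$ in filtration degree two. Indeed, $U_{\mathsf d}/(\hbar,\mu)=U/\hbar U$, and the argument of Lemma \ref{le:quad} shows that $\lambda U\g\oplus\mu U\g$ embeds in $D_{\lambda,\beta}$.
\end{proof}

\end{document}
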